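\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[in]{fullpage}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{ex}[theorem]{Example}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\kk}{\mathsf{k}}
\newcommand{\mm}{\mathsf{m}}
\newcommand{\sI}{\mathsf{I}}
\newcommand{\Sf}{\mathfrak{S}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\SO}{\operatorname{SO}}
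\newcommand{\SU}{\operatorname{SU}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\def\1{{\bf 1}}
\def\e{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}

\title[Optimal lattice counting]{Optimal error terms for lattice counting on symmetric spaces of large rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the exact order of the error term for lattice counting in norm balls of $\Sp(2n,\R)$, $\SO_e(n,n)$, $\SU(n,n)$, $\Sp(n,n)$ and $\SO^*(4n)$, when $n$ is large and the centre is rational. For radius $T$ the relative error is $O(T^{-2})$, and this is best possible. The result covers $\Sp(2n,\Z)$ and, for a dense set of centres, every lattice in $\Sp(2n,\R)$. For integral lattices we also obtain an asymptotic formula for the number of points on a single sphere.
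\end{abstract}

\maketitle

\section{Introduction}\label{Sect1}

Let $\Gamma$ be a lattice in a semisimple Lie group $G$. For a reasonable family of balls in $G$, or in a homogeneous space of $G$, the number of lattice points in a ball is asymptotic to its volume. The finer problem is the size of the difference. Kr\"otz, Sayag and Schlichtkrull \cite{KSS} obtain a power saving for an averaged form of this difference on wavefront real spherical spaces, and they recall two classical benchmarks. One is Selberg's exponent $2/3$ for the hyperbolic plane, which marks what the spectral method can do. The other is the Euclidean ball of radius $T$ in dimension $m\geq5$, where the truth is known: the error has order $T^{m-2}$, the size of the jumps of the counting function (see \cite{Fr}). This paper is about statements of the second kind for symmetric spaces of large rank.

The model case is the Siegel modular group with the norm $\|g\|^2=\tr gg^{t}$. We show that for all sufficiently large $n$
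\begin{equation}\label{model}
\#\{\gamma\in\Sp(2n,\Z)\mid \|\gamma\|\leq T\}=c_nT^{n(n+1)}+O\big(T^{n(n+1)-2}\big).
\end{equation}
Since $\|\gamma\|^2$ is an integer, the error term cannot be improved. For comparison, the general methods of \cite{GN}, \cite{GNY} save $T^{-\delta}$ with $\delta$ of order $1/n$, and the analogue of Selberg's bound would save about $T^{-1}$.

The main result, Theorem \ref{thm main}, is the corresponding statement for five families of classical groups and for all lattices, cocompact or not, for which the centre of the balls is rational. Theorem \ref{thm sphere} gives an asymptotic formula for the number of $\gamma$ with $\|\gamma\|^2=N$. The lower bound required for $n$ is absolute, but our proof makes it very large. We prove nothing for small $n$, for irrational centres, or for spaces $G/H$ with $H$ non-compact.

Our approach is a circle method on $\Gamma$. Section \ref{Sect2} contains the setup and the theorems, and Section \ref{Sect3} the input from harmonic analysis. In Section \ref{Sect4} we deduce the theorems from a Weyl inequality for the sums $\sum e^{2\pi i\alpha\|\gamma\|^2}$, stated as Hypothesis W. The heart of the matter is Section \ref{Sect5}, where we show that an exponential sum over the orbit $\{\gamma\gamma^*\}$ is large at very few frequencies. The spectrum gives this only for frequencies in a tiny ball, and the action of $\Gamma$ on a torus then carries it to all frequencies. In Section \ref{Sect6} we factor the elements of $\Gamma$ and verify Hypothesis W.

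Several ideas come from elsewhere. Bilinear forms on the minor arcs of a group orbit were introduced by Bourgain and Kontorovich \cite{BK}. The transport of large Fourier coefficients by a group is modelled on Bourgain, Furman, Lindenstrauss and Mozes \cite{BFLM}. The duality argument in Proposition \ref{local} is that of Hal\'asz and Montgomery \cite{Mo}. That very non-tempered parameters have small spectral density was exploited for $\SL(n,\Z)$ by Blomer and Lutsko \cite{BL}.

\section{Geometric counting in large rank}\label{Sect2}

\subsection{The groups}
Let $\F$ be $\R$, $\C$ or $\mathbb H$, let $g^*$ denote the conjugate transpose, and put
$$J=\begin{pmatrix}0&\1\\ \pm\1&0\end{pmatrix}\in\GL(2n,\F).$$
We let $G$ be the identity component of the commutator group of $\{g\mid g^*Jg=J\}$. The restricted roots are $\pm e_i\pm e_j$, with multiplicity $\beta=\dim_\R\F$, and $\pm2e_i$, with multiplicity $\kappa$:
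$$\begin{array}{c|ccccc}
G&\Sp(2n,\R)&\SO_e(n,n)&\SU(n,n)&\Sp(n,n)&\SO^*(4n)\\ \hline
(\beta,\kappa)&(1,1)&(1,0)&(2,1)&(4,3)&(4,1)
\end{array}$$
The half sum $\rho$ of the positive roots has coordinates $\rho_i=\beta(n-i)+\kappa\leq\beta n$. Put $d=\sum\rho_i$. We always assume $n\geq400$, so that $0.45\,n^2\leq d\leq3n^2-1$. Let $\tilde K$ be the group of unitary matrices commuting with $J$, and let $K=\tilde K\cap G$.

Let $\Hc$ be the space of Hermitian $2n\times2n$ matrices, with $\la v,v'\ra=\re\tr vv'$. Its dimension $D$ is at most $8n^2$. Matrices act on $\Hc$ by $g\cdot v=gvg^*$, and $G/K$ is the orbit $G\cdot\1$. The function $f(g)=\|g\|^2=\tr gg^*$ on $G$ satisfies
\begin{equation}\label{f}
f(g^{-1})=f(g),\qquad f(gh)=\la g^*g,h\cdot\1\ra\leq f(g)f(h),\qquad |g\cdot v|\leq f(g)|v|.
\end{equation}
Each point $g\cdot\1$ can be written as $k\cdot\diag(x,x^{-1})$ with $k\in\tilde K$ and $x=(x_1\geq\dots\geq x_n\geq1)$. With $y_i=x_i+x_i^{-1}-2$ we have $f=2n+\sum y_i$, and the invariant measure is a multiple of
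\begin{equation}\label{Haar}
\prod_{i<j}|y_i-y_j|^\beta\ \prod_i\big(y_i(y_i+4)\big)^{(\kappa-1)/2}\,dy\,dk.
\end{equation}

Let $\Gamma<G$ be a lattice, and normalize the Haar measure by $\vol(G/\Gamma)=1$. Put
$$B_X=\{g\in G\mid f(g)\leq X\},\qquad \Gamma_X=\Gamma\cap B_X,\qquad V(X)=\vol(B_X).$$
Implied constants may depend on $n$ and $\Gamma$, and $C$ denotes constants of this kind. It is essential that the exponents $p$, $s$, $C_1$, $\eta$ of Sections \ref{Sect5} and \ref{Sect6} depend on neither. We write $e(t)=e^{2\pi it}$ and fix $c=1/1000$.

Scaling $y$ in \eqref{Haar} shows that for $X\geq4n$
\begin{equation}\label{V}
V(X)\asymp X^d(\log X)^\iota,\qquad V'(X)\asymp V(X)/X,\qquad V^{(j)}(X)\ll_j V(X)/X^j,
\end{equation}
where $\iota=1$ if $\kappa=0$ and $\iota=0$ otherwise. For $\kappa=1$ the function $V(X)$ is a multiple of $(X-2n)^d$. Thickening the points of $\Gamma$ on the left or on the right gives, uniformly in $g\in G$,
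\begin{equation}\label{discrete}
\#\{\gamma\in\Gamma\mid f(\gamma g)\leq X\}+\#\{\gamma\in\Gamma\mid f(g\gamma)\leq X\}\ll V(X).
\end{equation}
The measure \eqref{Haar} is $\ll\prod x_i^{\rho_i}\,dx_i/x_i$, and $\rho_i\geq1$ for $i<n$. Hence $\prod_{i<n}(X/x_i)^{1/2}$ has bounded mean on $B_X$, and thickening gives
\begin{equation}\label{shape}
\#\Big\{\gamma\in\Gamma_{2X}\ \Big|\ \prod_{i<n}(x_i/X)\leq\delta\Big\}\ll\delta^{1/2}V(X).
\end{equation}

\subsection{Rational centres}
Let $\kk\subset\R$ be a totally real number field with ring of integers $\Oc$. For a positive integer $C$ put
$$\Mc(C)=\{x\in\kk\mid Cx\in\Oc,\ |x^\sigma|\leq C\text{ for all embeddings }\sigma\neq\mathrm{id}\}.$$
Sums and products of elements of $\Mc(C)$ lie in some $\Mc(C')$. Taking norms shows that $|x|\gg_C1$ for $0\neq x\in\Mc(C)$. So $\Mc(C)$ is uniformly discrete in $\R$.

\begin{definition}
The centre is {\rm rational} for $\Gamma$ if $f(\Gamma)\subset\Mc(C)$ for some $\kk$ and $C$.
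\end{definition}

Moving the centre of the balls in $G/K$ amounts to conjugating $\Gamma$.

\begin{ex}\label{examples}
(1) The centre is rational if $f(\Gamma)\subset\Z$, for instance for $\Gamma=\Sp(2n,\Z)$.

(2) Let $\diag(c_1,\dots,c_{2n})$, $c_i\in\kk\neq\Q$, be a Hermitian form over $\kk$, over a CM-extension, or over a totally definite quaternion algebra. Assume that it has signature $(n,n)$ and that its conjugates are definite. Its unit group gives a cocompact lattice with $f(\gamma)=\sum|c_i/c_j|\,|\gamma_{ij}|^2$, and the centre is rational.

(3) {\it Every lattice in $\Sp(2n,\R)$ has a dense set of rational centres.} By arithmeticity \cite{Ma} and the classification of forms \cite[\S2.3]{PR}, $\Gamma$ is commensurable with ${\bf G}(\Oc)$. Here ${\bf G}$ is the unitary group of a diagonal Hermitian form over a quaternion algebra over $\kk$, possibly split, and ${\bf G}$ is compact at the other real places. Choose a pure quaternion $u$ with $u^2<0$. For suitable signs $\diag(\pm u)/\sqrt{-u^2}$ is an element of $G$ with square $-\1$ and maximal compact centralizer. After conjugation it equals $\pm J$. Then $f(\gamma)=-\tr(\gamma J\gamma^{-1}J)$ is a $\kk$-rational matrix coefficient of the adjoint representation. There $\Gamma$ preserves an $\Oc$-lattice and is bounded at the other places, so the centre is rational. Its translates under the dense subgroup ${\bf G}(\kk)$ are rational as well.
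\end{ex}

\subsection{The error term}
The problem has the following history. Selberg obtained the relative error $X^{-1/3}$ for $\SL(2,\Z)$, see \cite[Ch.~12]{Iw}. Asymptotic formulas on affine symmetric spaces are due to Duke, Rudnick and Sarnak \cite{DRS} and to Eskin and McMullen \cite{EM}. Error terms for general lattices were given in \cite{GN} and improved for norm balls of higher rank in \cite{GNY}. For $\SL(n,\Z)$, Blomer and Lutsko \cite{BL} saved a power of $X$ which does not deteriorate with $n$, but which stays short of $X^{-1}$. For the same group and $n\geq4$, Chatzakos, Dimakis and Katsivelos \cite{CDK} reached $X^{-1+\e}$ for almost all centres. They also noted that the jumps prevent anything better than $X^{-1}$ at the identity. These error terms all come from spectral methods. For $\Sp(2n,\R)$ the heuristic of \cite[\S1.2]{BL} puts the limit of that method at $X^{-d/(2d+1)}$, even if the spectrum were tempered.

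\begin{theorem}\label{thm main}
There is an absolute constant $n_0$ with the following property. Let $n\geq n_0$, let $G$ be one of the five groups above, and let $\Gamma<G$ be a lattice for which the centre is rational. Then
$$\sup_{X\leq t\leq X+1}\big|\#\Gamma_t-V(t)\big|\asymp\frac{V(X)}X\qquad(X\geq4n).$$
\end{theorem}

With $X=T^2$ this contains \eqref{model}. Suppose now that $f(\Gamma)\subset\Z$. The trace is integral on the $\Z$-span $L$ of $\Gamma\cdot\1$, and $L$ has rank at most $D$ (see Section \ref{torus}). So $f$ modulo $q$ is constant on the cosets of the kernel $\Gamma(q)$ of the action on $L/qL$. Let $\mathsf g(a/q)$ be the mean of $e(af/q)$ over the finite group $\Gamma/\Gamma(q)$, and put
$$\Sf(N)=\sum_{q\geq1}\ \sum_{a\in(\Z/q)^\times}\mathsf g(a/q)\,e(-aN/q).$$

\begin{theorem}\label{thm sphere}
Let $n\geq n_0$ and $f(\Gamma)\subset\Z$. Then $\Sf(N)$ converges absolutely, and there is $\theta=\theta(n)>0$ with
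$$\#\{\gamma\in\Gamma\mid f(\gamma)=N\}=\big(\Sf(N)+O(N^{-\theta})\big)V'(N).$$
For $\Gamma=\Sp(2n,\Z)$ one has $\Sf(N)\asymp1$.
\end{theorem}

\begin{rmk}
In particular there are $\asymp X^d/\log X$ matrices $\gamma\in\Sp(2n,\Z)$ for which $\|\gamma\|^2$ is a prime below $X$. For $n=1$ this is the hyperbolic prime number theorem of Friedlander and Iwaniec \cite{FI}, whose lower bound is conditional.
\end{rmk}

\section{Generalities on the spherical spectrum}\label{Sect3}

In this section $\Gamma$ is an arbitrary lattice. For $t\in\R^n$ we write $\exp t=\diag(e^t,e^{-t})$. Let $\varphi_\nu$, $\nu\in\C^n$, be the spherical functions, with imaginary $\nu$ tempered, and put $\hat h(\nu)=\int h\varphi_\nu$. The pre-trace formula reads
\begin{equation}\label{pretrace}
\sum_{\gamma\in\Gamma}h(\gamma)=\int\hat h(\nu)\,d\mm(\nu)\qquad(h\in C_c^\infty(K\backslash G/K)).
\end{equation}
Here $\mm$ is a positive measure on the spherical unitary dual, with mass $1$ at the trivial representation. We need three known facts.

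\begin{enumerate}
\item[(S1)] For $\lambda\in\R^n$ one has $\mm\{\nu\mid|\im\nu-\lambda|\leq1\}\ll\prod_{\alpha>0}(1+|\la\alpha,\lambda\ra|)^{m_\alpha}$, where $m_\alpha$ is the multiplicity of $\alpha$. This is \eqref{pretrace} for a test function which has fixed support and is bounded by the right hand side, and whose transform is non-negative on the unitary dual and at least $1$ on the window. See \cite[\S7]{DKV} and the proof of \cite[Lemma 1]{BL}.
\item[(S2)] For non-trivial unitary $\nu$ and dominant $t$ one has $|\varphi_\nu(\exp t)|\ll_\e\prod_{\alpha}e^{-(1/2-\e)\alpha(t)}$, where $\alpha$ runs through any strongly orthogonal set of positive roots \cite[Thm.~1.1]{Oh}. With $e_1+e_2,e_3+e_4,\dots$ this gives $|\varphi_\nu(\exp t)|\ll e^{-\frac13\sum|t_i|}\leq e^{-\rho(t)/12n}$.
\item[(S3)] The unitary representation with parameter $\nu$ is unitarily induced from the Levi subgroup $M$ which centralizes $\im\nu$ \cite[Thm.~16.10]{Kn}. The inducing spherical function is bounded, so $\re\nu$ lies in the convex hull of the orbit of $\rho_M$ under the Weyl group of $M$ \cite[Ch.~IV, Thm.~8.1]{He}.
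\end{enumerate}

Let $r(\nu)$ be the number of non-zero coordinates of $\im\nu$, and put $p(\nu)=25n/\max(1,r(\nu))$.

\begin{lemma}\label{spectrum}
For non-trivial unitary $\nu$ one has $\|\varphi_\nu\|_{L^{p(\nu)}(G)}\ll1$. If $T\geq1$ and $S\geq T^{400n^2}$, then
$$\int_{\nu\ {\rm non\text{-}trivial}}(1+|\nu|/T)^{-9n^2}S^{-1/p(\nu)}\,d\mm(\nu)\ll S^{-1/50n}.$$
\end{lemma}

\begin{proof}
For $r=r(\nu)=0$ the first claim follows from (S2). Let $r\geq1$. Up to order and signs of the coordinates, $M$ lies in the Levi subgroup with factors $\GL(r,\F)$ and the group of the same type as $G$ in rank $n-r$. The half sum of this Levi subgroup has the coordinates $\rho_{r+1},\dots,\rho_n$ and $r$ further ones. Among the latter the $i$-th largest absolute value is at most $\beta(r+1-i)/2$. Take $l_1$ coordinates of the first kind and $l_2$ of the second, and put $l=l_1+l_2$. The sum of their absolute values falls short of $\rho_1+\dots+\rho_l$ by at least
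$$\beta rl_1+\beta\sum_{i=1}^{l_2}\Big(n-l_1-i-\frac{r+1-i}2\Big)\geq\beta\Big((r-l_2)l_1+\frac{l_2n}5\Big)\geq\frac{\beta rl}5.$$
Here we used $l_2\leq r\leq n$ and $l_1+r\leq n$. Since $\rho_i\leq\beta n$, summation by parts and (S3) show that every Weyl conjugate of $\re\nu$ is at most $(1-r/5n)\rho$ on the positive chamber. By the standard bound \cite[Prop.~7.15]{Kn} we get $|\varphi_\nu(\exp t)|\ll(1+|t|)^Ce^{-r\rho(t)/5n}$. This proves the first claim.

The parameters with $r(\nu)=r$ and $|\nu|\leq T$ are covered by $O(T^r)$ windows, whose centres have at most $r$ non-zero coordinates. By (S1) their total mass is $\ll T^{r(1+2\beta(n-1)+\kappa)}\leq T^{8nr}$. For $r\geq1$ they therefore contribute $\ll T^{8nr}S^{-r/25n}\leq S^{-r/50n}$ to the integral, and so do the dyadic ranges $|\nu|>T$. The case $r=0$ contributes $\ll S^{-1/25n}$.
\end{proof}

\begin{lemma}\label{smooth}
\begin{enumerate}
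\item Let $u$ be smooth and supported in $[\frac12,2]$, with $u^{(j)}\ll_jX^{cj}$ for $j\geq0$. Let $\Gamma'<\Gamma$ be normal and of finite index. Then, uniformly in $\Gamma'$ and $\gamma_0\in\Gamma$,
$$\sum_{\gamma\in\gamma_0\Gamma'}u(f(\gamma)/X)=\frac1{[\Gamma:\Gamma']}\int u(t/X)V'(t)\,dt+O\big(V(X)X^{-3}\big).$$
\item Let $E\subset G$ be bounded and right $K$-invariant, and let $0<\delta\leq1$. Suppose that the $\delta$-neighbourhood $E'$ of $E$ in $G/K$ has volume at most $S$, where $S\geq\delta^{-400n^2}$. Then
$$\int_{G/\Gamma}\#(g\Gamma\cap E)^2\,dg\ll S^2.$$
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $h=u(f/X)$ and $T=X^c$. Invariant derivatives of $f$ are $\ll f$, so the $j$-th power of the Laplacian of $h$ is $\ll T^{2j}$. Integration by parts and H\"older's inequality give
$$\hat h(\nu)\ll(1+|\nu|/T)^{-9n^2}S^{1-1/p(\nu)}$$
with $S=V(2X)+X^d$. For $\Gamma'=\Gamma$ the claim follows from \eqref{pretrace} and Lemma \ref{spectrum}, because $d/50n\geq3$. For a coset, \eqref{pretrace} holds with a complex measure which has mass $1/[\Gamma:\Gamma']$ at the trivial representation. By Cauchy--Schwarz it is dominated by the measure $\mm$ of $\Gamma'$. The latter satisfies (S1) with the same constant, since $\Gamma'\subset\Gamma$.

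(2) Let $\psi$ be a smooth $K$-bi-invariant probability density at scale $\delta$, such that $F=\1_{E'}*\psi\geq\1_E$. We have $\int_{G/\Gamma}|\sum_\gamma F(g\gamma)|^2dg=\sum_\gamma(F^**F)(\gamma)$. For non-trivial $\nu$ the transform of $F^**F$ is
$$|\hat\psi(\nu)|^2\int_{E'}\int_{E'}\varphi_\nu(g^{-1}g')\,dg\,dg'\ll(1+\delta|\nu|)^{-9n^2}S^{2-1/p(\nu)},$$
and at the trivial representation it is at most $S^2$. Apply Lemma \ref{spectrum} with $T=1/\delta$.
\end{proof}

For $h\in G$ and $0\leq\tau\leq1$ put $h_\tau=(h^*h)^{\tau/2}\in G$. Then $h\in Kh_1$ and $f(h_\tau)\leq2nf(h)^\tau$. The next lemma says that the geodesic $\tau\mapsto h_\tau$ is rarely deep in a cusp.

\begin{lemma}\label{cusp}
Uniformly in $\tau$ one has $\vol\{h\in B_X\mid h_\tau\notin B_R\Gamma\}\ll V(X)R^{-n/100}$.
\end{lemma}

\begin{proof}
Let $R$ be large. Let $\phi$ be the characteristic function of the complement of $B_R\Gamma$ in $G/\Gamma$, and $\psi$ that of $B_{4n}\Gamma$. The average of $\psi$ over $B_{R/4n}$ is orthogonal to $\phi$. By Lemma \ref{spectrum} this averaging operator has norm $\ll R^{-d/25n}$ on $K$-invariant functions of mean zero. Hence $\int\phi\ll R^{-d/25n}\|\phi\|_2$, and so $\int\phi\ll R^{-n/100}$.

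Fix $t\in\R^n$ and let $E=K\exp\{t'\mid|t'-t|\leq1\}K$. Thickening gives $\#(g\Gamma\cap E)\ll\vol(E)$ for all $g$. So the proportion of $E$ outside $B_R\Gamma$ is $\ll R^{-n/100}$. Now $k'\exp(t')k$ differs from $\exp(t)k$ by a bounded factor on the left. Hence the same bound holds for the proportion of $k\in K$ with $\exp(t)k\notin B_R\Gamma$. Integration in polar coordinates proves the lemma.
\end{proof}

\section{Counting with error terms}\label{Sect4}

From now on the centre is rational. Fix a smooth function $w\geq0$ supported in $[\frac12,2]$ with $\sum_jw(t/2^j)=1$ for $t>0$. Then $w(1)=1$. For large $X$ put
$$\Phi(\alpha)=\sum_{\gamma\in\Gamma}w(f(\gamma)/X)e(\alpha f(\gamma)),\qquad\Phi_0(\alpha)=\int w(t/X)e(\alpha t)V'(t)\,dt.$$
By \eqref{V} we have $\Phi_0(\alpha)\ll_jV(X)(1+X|\alpha|)^{-j}$ for all $j$. Let $C_0$ be a large integer which depends only on $\Gamma$; it is specified in Lemma \ref{spread}. The {\it height} of $\alpha\in\R$ is
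$$\Lambda(\alpha)=\min\big\{|q|+X|q\alpha-a|\ \big|\ q,a\in\Mc(C_0),\ q\neq0\big\}.$$
Minkowski's theorem for the lattice $\Oc^2$ shows that $1\ll\Lambda(\alpha)\leq2X^{1/2}$. Let $|\alpha|\leq1$ and $\Lambda(\alpha)\leq\Lambda\ll X^{1/2}$. There are $\ll\Lambda$ choices of $q$, then $\ll|q|$ choices of $a$, and each pair gives an interval of length $2\Lambda/(X|q|)$. Thus
\begin{equation}\label{measure}
\vol\{\alpha\in[-1,1]\mid\Lambda(\alpha)\leq\Lambda\}\ll\Lambda^2/X.
\end{equation}

\bigskip
\noindent{\bf Hypothesis W:} {\it For all large $X$ and all $\alpha\in\R$ one has $\Phi(\alpha)\ll V(X)\Lambda(\alpha)^{-2000}$.}

\bigskip
In Section \ref{Sect6} we verify this for all $n$ above an absolute constant $n_0$. Here we derive the two theorems from it.

\begin{proof}[Proof of Theorem \ref{thm main}]
Since $f(\Gamma)$ is uniformly discrete, $\#\Gamma_t$ is constant on a subinterval of $[X,X+1]$ of length $\gg1$. On this subinterval $V$ increases by $\gg V(X)/X$. This is the lower bound.

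Let $\mu$ and $\mu_0$ be the positive measures on $\R$ with Fourier transforms $\Phi$ and $\Phi_0$. For the upper bound it suffices to show that their distribution functions differ by $O(V(X)/X)$, since we can then sum over $X=2^j$. By Lemma \ref{smooth}(1),
\begin{equation}\label{near zero}
\Phi(\alpha)-\Phi_0(\alpha)\ll V(X)X^{-3}\qquad(|\alpha|\leq X^{c-1}).
\end{equation}
Multiplying $\mu_0$ by $1+O(X^{-3})$, we may assume that the total masses agree. The density of $\mu_0$ is $\ll V(X)/X$. By Esseen's smoothing inequality \cite[XVI.3, Lemma 2]{Fe} it remains to prove
$$\int_{-1}^1|\Phi(\alpha)-\Phi_0(\alpha)|\,\frac{d\alpha}{|\alpha|}\ll\frac{V(X)}X.$$
For $|\alpha|\leq X^{-2}$ use the trivial bound $\Phi-\Phi_0\ll|\alpha|XV(X)$, and for $X^{-2}\leq|\alpha|\leq X^{c-1}$ use \eqref{near zero}. For $|\alpha|\geq X^{c-1}$ the term $\Phi_0$ is negligible. Let $(q,a)$ attain the height of $\alpha$. If $a=0$, then $\Lambda(\alpha)\gg X^c$, and Hypothesis W gives $\Phi(\alpha)\ll V(X)X^{-2}$, which is enough. If $a\neq0$, then $|q\alpha|\gg1$ and so $1/|\alpha|\ll\Lambda(\alpha)$. By \eqref{measure} these $\alpha$ contribute
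$$\ll V(X)\sum_{\Lambda\ \rm dyadic}\Lambda^{1-2000}\,\frac{\Lambda^2}X\ll\frac{V(X)}X.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm sphere}]
Take $\kk=\Q$ and $X=N$. The number to be counted is $\int_0^1\Phi(\alpha)e(-\alpha N)\,d\alpha$. Put $\theta=1/(64n^4)$. The major arcs are the sets $\alpha=a/q+\alpha'$ with $q\leq X^\theta$, $(a,q)=1$ and $|\alpha'|\leq X^{\theta-1}$. For such $q$ the index of $\Gamma(q)$ is at most $q^{D^2}\leq X$, and Lemma \ref{smooth}(1) gives
$$\Phi(a/q+\alpha')=\mathsf g(a/q)\Phi_0(\alpha')+O(V(X)X^{-2}).$$
Put $\alpha'=0$ and let $X\to\infty$. Since $\Lambda(a/q)\gg q$ for $X\geq q^2$, Hypothesis W shows that $\mathsf g(a/q)\ll q^{-2000}$. So $\Sf(N)$ converges, and by Fourier inversion the major arcs contribute $(\Sf(N)+O(N^{-\theta}))V'(N)$. Off the major arcs $\Lambda(\alpha)\gg X^\theta$. By Hypothesis W and \eqref{measure} the rest of the integral is $\ll V(X)X^{-1-\theta}$.

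Let $\Gamma=\Sp(2n,\Z)$. It maps onto $\Sp(2n,\Z/q)$ for all $q$. Hence $\Sf(N)=\prod_p\Sf_p(N)$, where $\Sf_p$ is the density of the distribution of $f$ on $\Sp(2n,\Z_p)$. The bound for $\mathsf g$ shows that $\Sf_p$ is continuous on $\Z_p$ and that $\Sf_p=1+O(p^{-2})$. On the matrices $\left(\begin{smallmatrix}\1&\diag(b)\\0&\1\end{smallmatrix}\right)$ we have $f=2n+\sum b_i^2$. Every $p$-adic integer is a sum of four squares. So $f$ takes each value in $\Z_p$ at a point with $b_1=1$, where $df\neq0$. Thus $\Sf_p$ is positive, hence bounded below.
\end{proof}

\section{Large values of exponential sums over the orbit}\label{Sect5}

\subsection{Frequencies in a small ball}
For large $Z$ the points $\gamma\cdot\1/Z$, $\gamma\in\Gamma_Z$, lie close to the cone of matrices $k\cdot\diag(A,0)$, where $k\in\tilde K$ and $A$ is a Hermitian $n\times n$ matrix. Let $\sigma_0$ be the law of $k\cdot\diag(A,0)$ when $k$ is uniform and $A$ has density $e^{-\pi|A|^2}$. Then
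$$\hat\sigma_0(\xi)=\int_{\tilde K}e^{-\pi|(k^*\xi k)_{11}|^2}dk,$$
where the index denotes the upper left $n\times n$ block. In the appendix we prove:

\begin{lemma}\label{cone}
For every $\e>0$ there is $p_0\geq1$ such that the following holds for all large $n$. If $\Xi\subset\Hc$ lies in the ball of radius $T\geq1$ about $0$ and its points have mutual distances $\gg1$, then $\sum_{\xi\in\Xi}\hat\sigma_0(\xi)^{p_0}\ll T^{\e n^2}$.
\end{lemma}

\begin{prop}\label{local}
For every $\e>0$ there is $p\geq1$ such that the following holds for all large $n$. Let $\xi_1,\dots,\xi_N\in\Hc$ be $1/Z$-separated points in a ball of radius $Z^{c-1}$, and let $|z_i|\leq1$. Then
$$\sum_{\gamma\in\Gamma_Z}\Big|\sum_{i=1}^Nz_i\,e(\la\xi_i,\gamma\cdot\1\ra)\Big|\ll Z^dN\big(Z^{\e n^2}/N\big)^{1/p}.$$
\end{prop}

\begin{proof}
We may centre the ball at $0$. Put $\delta=Z^{-c}$, and let $\sigma$ be the image of the Haar measure under $h\mapsto h\cdot\1/Z$. Divide $\Hc$ into cubes $Q$ of side $\delta$, and keep those which meet a fixed large ball. Put $S(Q)=\sigma(CQ)+Z^d\delta^D$, where $CQ$ is the concentric cube. Then $S(Q)\geq\delta^{-400n^2}$. If $C$ is large, the $\delta$-neighbourhood of $\{h\mid h\cdot\1/Z\in Q\}$ has volume at most $S(Q)$.

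Let $n_g(Q)$ be the number of $\gamma\in\Gamma$ with $g\gamma\cdot\1/Z\in Q$. By Lemma \ref{smooth}(2), the mean of $n_g(Q)^2$ over a fixed neighbourhood of $\1$ in $G$ is $\ll S(Q)^2$. So there is a $g$ in this neighbourhood with
$$\sum_Qn_g(Q)^2/S(Q)\ll\sum_QS(Q)\ll Z^{d+1}.$$
Write $F(v)=\sum z_ie(Z\la\xi_i,g^{-1}\cdot v\ra)=\sum z_ie(\la\xi_i',v\ra)$. The $\xi'_i$ have size $\ll1/\delta$ and mutual distances $\gg1$. By Cauchy--Schwarz, the square of the sum in the proposition is
\begin{equation}\label{CS}
\ll Z^{d+1}\sum_QS(Q)\sup_Q|F|^2.
\end{equation}

Let $\sigma_1$ be the sum of $\sigma_0$ and a Gaussian measure on $\Hc$. We claim that
\begin{equation}\label{dominate}
S(Q)\ll Z^{d+3n}\sigma_1(C'Q).
\end{equation}
The Gaussian accounts for the term $Z^d\delta^D$. Next, $k\cdot\diag(x,x^{-1})=k\cdot\diag(y,0)+O(1)$, and $\tilde K$ contains $\diag(u,u)$ for every unitary $u$. By \eqref{Haar}, after its points are moved by $O(1/Z)$, the measure $\sigma$ becomes a multiple of the image of
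$$\det(A(A+4))^{(\kappa-1)/2}\,dA\,dk\qquad(A>0)$$
under $(k,A)\mapsto k\cdot\diag(A,0)/Z$. This density has mean $\ll Z^{2n}$ on every cube of side at least $1$ in the region $|A|\ll Z$. That is clear for $\kappa\geq1$. For $\kappa=0$ it follows by integrating $|\det A|^{-1/2}$ over one diagonal entry after the other. For fixed $k$, the $A$ which are mapped near $CQ$ lie in a cube of side $\ll\delta Z$. The space of all $A$ has dimension $d'\leq d+n$, so these $A$ have mass $\ll Z^{d+3n}\delta^{d'}$. If there is any such $A$, then the same $k$ contributes $\gg\delta^{d'}$ to $\sigma_0(C'Q)$. This proves \eqref{dominate}.

Since $F$ has frequencies $\ll1/\delta$, the supremum of $|F|^2$ on a ball of radius $\ll\delta$ about $v$ is bounded by a constant times a fixed average of the values $|F(v+u)|^2$. By H\"older's inequality and Lemma \ref{cone},
$$\sum_Q\sigma_1(C'Q)\sup_Q|F|^2\ll\sup_u\int|F(v+u)|^2d\sigma_1(v)\leq\sum_{i,j}\hat\sigma_1(\xi_i'-\xi_j')\ll N^{2-1/p_0}\delta^{-\e n^2/p_0}.$$
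Insert this and \eqref{dominate} in \eqref{CS}, and put $p=2p_0$. The sum in the proposition is then $\ll Z^{d+2n}N(Z^{c\e n^2}/N)^{1/p}$. For large $n$ we have $2n\leq(1-c)\e n^2/p$, and the proof is complete.
\end{proof}

\subsection{The torus}\label{torus}
Let $W\subset\Hc$ be the real span of $G\cdot\1$. By Borel's density theorem $W$ has a basis $(v_i)$ of elements $\gamma\gamma^*$, and a basis $(v'_i)$ of elements $\gamma^*\gamma$, with $\gamma\in\Gamma$. By \eqref{f} the coordinates $\la v'_i,v\ra$ of all $v\in\Gamma\cdot\1$ lie in one set $\Mc(C)$. Cramer's rule then gives:
\begin{equation}\label{Cramer}
\text{every $v\in\Gamma\cdot\1$ is a combination of the $v_i$ with coefficients in a fixed $\Mc(C)$.}
\end{equation}
Let $L$ be the $\Oc$-span of $\Gamma\cdot\1$. For $v\in L$ let $v^\circ$ be the vector of the non-trivial conjugates of these coefficients, and let $W^\circ$ be the real vector space in which it lies. (For $\kk=\Q$ we have $W^\circ=0$.) The map $v\mapsto(v,v^\circ)$ embeds $L$ as a lattice in $W\times W^\circ$. The group $\Gamma$ acts on $L$ and hence on $W^\circ$. The action on $W^\circ$ is bounded by \eqref{Cramer}, so we can give $W^\circ$ an invariant inner product.

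The characters of $L$ form a torus $\hat L$, which we write additively. For $\delta>0$ let $\Nc(\delta)\subset\hat L$ consist of the characters
$$v\mapsto e\big(\la\xi,v\ra+\la\xi^\circ,v^\circ\ra\big)\qquad(\xi\in W,\ |\xi|\leq\delta;\ \ \xi^\circ\in W^\circ,\ |\xi^\circ|\leq1).$$
We call a subset of $\hat L$ {\it $\delta$-separated} if no difference of two distinct elements lies in $\Nc(\delta)$. For $\delta\leq1$ such a set has $\ll\delta^{-D}$ elements. By \eqref{f},
\begin{equation}\label{transport}
\chi\circ\gamma\in\Nc(\delta)\ \Longrightarrow\ \chi\in\Nc(f(\gamma)\delta)\qquad(\chi\in\hat L,\ \gamma\in\Gamma).
\end{equation}

\subsection{Arbitrary frequencies}
Let $Y$ be so large that $\#\Gamma_Y\leq Y^{d+1}$. Let $\Pc_j=\Gamma_Y\cdots\Gamma_Y$ be the set of products of $j$ elements of $\Gamma_Y$, and put $Z_j=Y^j$. Then $\Pc_j\subset\Gamma_{Z_j}$ and $\#\Pc_j\leq Z_j^{d+1}$. For $0<\lambda\leq1$ let $N_j(\lambda)$ be the largest size of a $1/Z_j$-separated set of characters $\chi$ with
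\begin{equation}\label{large}
\Big|\sum_{\gamma\in\Pc_j}z(\gamma)\chi(\gamma\cdot\1)\Big|\geq\lambda Z_j^{d+1},
\end{equation}
the maximum being taken also over all weights $|z(\gamma)|\leq1$.

\begin{theorem}\label{global}
For every $\e>0$ there are $s$ and $C_1\geq1$ such that for all large $n$
$$N_s(\lambda)\ll\lambda^{-C_1}Z_s^{\e n^2}.$$
\end{theorem}

\begin{proof}
Choose $s\geq\max(2000,16001/\e)$, and let $p$ be the exponent of Proposition \ref{local} for the value $1/s^2$ in place of $\e$. Trivially $N_{2000}(\lambda)\ll Y^{16000n^2}$. We show that
\begin{equation}\label{recursion}
N_j(\lambda)\ll\lambda^{-p-1}Y^{n^2/s}N_{j-1}(\lambda/2)\qquad(2000<j\leq s).
\end{equation}
Iteration then gives the theorem with $C_1=(p+1)s$. Write $Z=Z_j$, and let $\Theta$ be a $1/Z$-separated set on which \eqref{large} holds.

First we bound the number of elements of $\Theta$ in a translate $\chi_0+\Nc(Z^{c-1})$. Represent their differences from $\chi_0$ by pairs $(\xi_i,\xi_i^\circ)$. Divide them into $O(1)$ classes, in each of which the $\xi_i^\circ$ differ by at most $1$. In a class with $N$ elements the $\xi_i$ are then $1/Z$-separated. For suitable $|z_i|=1$ we get from \eqref{large}
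$$N\lambda Z^{d+1}\leq\sum_{\gamma\in\Gamma_Z}\Big|\sum_iz_i\,e(\la\xi_i,\gamma\cdot\1\ra)\,e(\la\xi_i^\circ,(\gamma\cdot\1)^\circ\ra)\Big|.$$
The vectors $\xi_i^\circ$ and $(\gamma\cdot\1)^\circ$ are bounded. So we can expand the last factor in its power series and apply Proposition \ref{local} to each term. This gives $N\ll\lambda^{-p}Z^{n^2/s^2}\leq\lambda^{-p}Y^{n^2/s}$. If $\Theta'$ is a maximal $Z^{c-1}$-separated subset of $\Theta$, it follows that
$$\#\Theta\ll\lambda^{-p}Y^{n^2/s}\,\#\Theta'.$$

Now we bound $\#\Theta'$. Fix for each element of $\Pc_j$ one factorization $\gamma\gamma'$ with $\gamma\in\Gamma_Y$ and $\gamma'\in\Pc_{j-1}$. The sum in \eqref{large} becomes $\sum_{\gamma\in\Gamma_Y}F_\gamma(\chi\circ\gamma)$, where each $F_\gamma$ is a sum of the same kind over $\Pc_{j-1}$. For each $\chi\in\Theta'$ there are at least $\frac\lambda2Y^{d+1}$ elements $\gamma$ with
$$|F_\gamma(\chi\circ\gamma)|\geq\tfrac\lambda2Z_{j-1}^{d+1}.$$
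On the other hand $Y/Z_{j-1}=Y^2/Z\leq Z^{c-1}$, because $jc\geq2$. So \eqref{transport} shows that for fixed $\gamma$ the characters $\chi\circ\gamma$, $\chi\in\Theta'$, are $1/Z_{j-1}$-separated. Hence the last inequality holds for at most $N_{j-1}(\lambda/2)$ of them. Counting the pairs $(\chi,\gamma)$ in both ways gives $\#\Theta'\leq\frac2\lambda N_{j-1}(\lambda/2)$. This proves \eqref{recursion}.
\end{proof}

\section{Proof of Hypothesis W}\label{Sect6}

Let $s$ and $C_1$ be given by Theorem \ref{global} for $\e=1/100$, and put $\eta=1/(600sC_1)$. These constants are absolute. Fix $\alpha$, and let $(q,a)$ attain its height $\Lambda=\Lambda(\alpha)$. We may assume that $\Lambda$ is large. Put
$$X_2=\Lambda^{3/2},\qquad X_1=X/X_2\geq\tfrac14\Lambda^{1/2},\qquad R=\Lambda^\eta.$$
We shall write $\Phi(\alpha)$ as an average of bilinear sums over products $\gamma_1\gamma_2$, with $f(\gamma_i)$ of size about $X_i$.

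\subsection{Separation of variables}

\begin{lemma}\label{separate}
There is a function $\Psi\in C_c^\infty(\Hc)$ with $0\leq\Psi\ll1$, supported in a ball of radius $\ll1$, such that $\|\hat\Psi\|_1\ll X_2^{16008n}$ and
$$\Phi(\alpha)=\sum_{\gamma\in\Gamma}e(\alpha f(\gamma))\int_G\Psi\Big(\frac{g^{-1}\cdot\1}{X_1}+\frac{g^{-1}\gamma\cdot\1}{X_2}\Big)dg+O\big(V(X)X_2^{-2000}\big).$$
\end{lemma}

\begin{proof}
Let $\Omega\subset\Hc$ be the cone of positive definite matrices. For $M\in\Omega$ let $\det M$ be the product of the eigenvalues. The involution $M^\dagger=JM^{-1}J^*$ of $\Omega$ commutes with $G$, and its fixed set is $G\cdot\1$. Let
\begin{equation}\label{mean}
P(M)=\frac2\pi\int_0^\infty\big(M^{-1}+t^2JMJ^*\big)^{-1}dt
\end{equation}
be the geometric mean of $M$ and $M^\dagger$. Then $P(M)\in G\cdot\1$ and $P(g\cdot M)=g\cdot P(M)$ for $g\in G$. The functions $\det M$ and
$$\ell(M)=\tfrac12\la M,JMJ^*\ra-n(X_1^{-2}+X_2^{-2})$$
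are $G$-invariant. Choose $0\leq\phi\in C_c^\infty(\Omega)$ with $\int_G\phi(g^{-1}\cdot\1)\,dg=1$. Choose a smooth $\omega$ with values in $[0,1]$, which is $0$ on $[0,1]$ and $1$ on $[2,\infty)$. With $\delta=X_2^{-4002}$ we define
$$\Psi(M)=\phi(P(M))\,w(\ell(M))\,\omega(\det M/\delta)\qquad(M\in\Omega),$$
and $\Psi=0$ off $\Omega$. The eigenvalues of $M$ relative to $P(M)$ are the square roots of those relative to $M^\dagger$, and the latter have sum $\la M,JMJ^*\ra$. Hence $M$ is bounded on the support of $\Psi$.

Let $\gamma\cdot\1=k\cdot\diag(x,x^{-1})$ and $M_\gamma=\1/X_1+\gamma\cdot\1/X_2$. Then $M_\gamma=k\cdot\diag(m,m')$ with
$$m_im_i'=X_1^{-2}+X_2^{-2}+(x_i+x_i^{-1})/X.$$
So $\ell(M_\gamma)=f(\gamma)/X$ and $\det M_\gamma\geq X_2^{-2}\prod_{i<n}(x_i/X)$. The integral in the lemma equals $w(f(\gamma)/X)\,\omega(\det M_\gamma/\delta)$. By \eqref{shape} this differs from $w(f(\gamma)/X)$ for only $\ll V(X)X_2^{-2000}$ elements $\gamma$.

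It remains to bound $\|\hat\Psi\|_1$. Consider derivatives at $M$ in directions $u$ with $-M\leq u\leq M$. Those of $M^{-1}$ and of $JMJ^*$ are bounded, as Hermitian forms, by constant multiples of the matrices themselves. This property passes to sums and inverses, hence by \eqref{mean} to $P(M)$. So all such derivatives of $\Psi$ are $O(1)$.

Now take $\phi_1\in C_c^\infty(\Omega)$ with $\int_{\GL(2n,\F)}\phi_1(g^{-1}\cdot\1)\,dg=1$, and decompose $\Psi$ into the pieces $\Psi(M)\phi_1(g^{-1}\cdot M)$. After the linear substitution $M\mapsto g\cdot M$, each piece has fixed support and bounded derivatives. So its Fourier transform has $L^1$-norm $O(1)$. The piece vanishes unless $g\cdot\1$ is bounded and has determinant $\gg\delta$. The invariant measure on $\Omega$ is $(\det M)^{-D/2n}dM$, so these $g$ have measure $\ll\delta^{-4n}$.
\end{proof}

Let $\mathcal D$ be a fundamental domain for the left action of $\Gamma$ on $G$, each element $x$ of which minimizes $f$ on $\Gamma x$. In Lemma \ref{separate} we write
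$$g=\gamma_1x,\qquad\gamma=\gamma_1\gamma_2,\qquad h=g^{-1}\gamma=x^{-1}\gamma_2\qquad(x\in\mathcal D,\ \gamma_1,\gamma_2\in\Gamma).$$
On the support of the integrand $f(g)\leq CX_1$ and $f(h)\leq CX_2$. Define $\tau\in[0,1]$ by $X_1^\tau=\Lambda^{1/4}$. For given $x$ we say:
\begin{itemize}
\item $\gamma_1$ is {\it good} if $f(g)\leq CX_1$ and $(g^{-1})_\tau\in B_R\Gamma$;
\item $\gamma_2$ is {\it good} if $f(h)\leq CX_2$ and $h_{j/s}\in B_R\Gamma$ for $j=1,\dots,s$.
\end{itemize}
To bound the terms in which one factor is not good, count the other factor by \eqref{discrete}, unfold, and apply Lemma \ref{cusp}. They contribute
$$\ll V(X_1)V(X_2)R^{-n/100}\ll V(X)X_2R^{-n/100},$$
which is $\ll V(X)\Lambda^{-2000}$ for large $n$. A good $\gamma_2$ exists only if $f(x)\leq R$, as the condition for $j=s$ shows. In the remaining terms we expand $\Psi$ in its Fourier integral, which separates $\gamma_1$ from $\gamma_2$. We obtain
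\begin{equation}\label{bilinear}
\Phi(\alpha)\ll V(X)\Lambda^{-2000}+X_2^{16008n}\sup_{x,\,z}\ \sum_{\gamma_1\ \rm good}\Big|\sum_{\gamma_2\ \rm good}z(\gamma_2)\chi_{\gamma_1}(\gamma_2\cdot\1)\Big|.
\end{equation}
Here $f(x)\leq R$ and $|z|\leq1$, and $\chi_\gamma\in\hat L$ is the character $v\mapsto e(\alpha\la\gamma^*\gamma,v\ra)$.

Good elements factor in $\Gamma$. For a good $\gamma_2$ write $h_{j/s}=g_j\gamma^{(j)}$ with $g_j\in B_R$ and $\gamma^{(j)}\in\Gamma$, taking $\gamma^{(0)}=\1$ and $\gamma^{(s)}=\gamma_2$. Then $\gamma^{(j)}(\gamma^{(j-1)})^{-1}=g_j^{-1}h_{1/s}g_{j-1}$. Hence
\begin{equation}\label{factor2}
\gamma_2\in\Pc_s\quad\text{for}\quad Y=CR^2X_2^{1/s},\qquad Z:=Y^s\asymp R^{2s}X_2\leq\Lambda^2.
\end{equation}
For a good $\gamma_1$ write $(g^{-1})_\tau=g'\gamma_a^{-1}$ with $g'\in B_R$ and $\gamma_a\in\Gamma$, and put $\gamma_b=\gamma_a^{-1}\gamma_1$. Then $\gamma_b^{-1}\in xK(g^{-1})_{1-\tau}\,g'$. Hence
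\begin{equation}\label{factor1}
\gamma_1=\gamma_a\gamma_b,\qquad f(\gamma_a)\ll R\Lambda^{1/4},\qquad f(\gamma_b)\ll R^2X_1\Lambda^{-1/4},\qquad f(\gamma_1)\ll RX_1.
\end{equation}

\subsection{The characters $\chi_{\gamma_1}$ are spread out}
This is the only place where the height of $\alpha$ enters.

\begin{lemma}\label{spread}
For a suitable choice of $C_0$, each translate of $\Nc(1/Z)$ contains $\chi_{\gamma_1}$ for at most $O(V(X_1)\Lambda^{-d/5})$ good elements $\gamma_1$.
\end{lemma}

\begin{proof}
Let $\gamma$ and $\gamma'$ be two such elements. Put $u=\gamma^*\gamma-\gamma'^*\gamma'\in W$ and $u_i=\la u,v_i\ra$. Then $u_i\in\Mc(C)$ and $u_i\ll RX_1$. There are $|\xi|\leq2/Z$ and $|\xi^\circ|\leq2$ with
$$\alpha\la u,v\ra\equiv\la\xi,v\ra+\la\xi^\circ,v^\circ\ra\pmod1\qquad(v\in L).$$
Apply this to $v\in\Oc v_i$. A linear form on $\kk\otimes_\Q\R$ which is integral on $\Oc$ is given by an element of the inverse different. Hence there are $b_i\in\Mc(C)$ with $b_i=\alpha u_i+O(1/Z)$. So far the constants do not depend on $C_0$. Now
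$$qb_i-au_i=(q\alpha-a)u_i+O(|q|/Z)\ll R\Lambda^{-1/2}.$$
The left hand side lies in a fixed set $\Mc(C')$ and $\Lambda$ is large, so it vanishes. Thus
\begin{equation}\label{collision}
(a/q)\,u_i=b_i\in\Mc(C),\qquad(\alpha-a/q)\,u_i\ll1/Z.
\end{equation}

Suppose first that $|q|\geq\Lambda^{1/2}$, and that $\gamma=\gamma_a\gamma_b$ and $\gamma'=\gamma'_a\gamma_b$ have the same second factor in \eqref{factor1}. Put $u'=\gamma_a^*\gamma_a-\gamma_a'^*\gamma'_a$. If $u'\neq0$, choose $i$ with
$$q':=\la u',v_i\ra=\la u,\gamma_b^{-1}\cdot v_i\ra\neq0.$$
By \eqref{Cramer} and \eqref{collision}, both $q'$ and $a'=(a/q)q'$ lie in a set $\Mc(C'')$ which does not depend on $C_0$. We choose $C_0$ to be a multiple of $C''$. Since $q'\ll R\Lambda^{1/4}$, we get
$$|q'|+X|q'\alpha-a'|=\frac{|q'|}{|q|}\Lambda<\Lambda,$$
contrary to the definition of the height. So $u'=0$, and $\gamma_b$ determines $\gamma_a$ up to the finite group $\Gamma\cap K$. The number to be bounded is therefore
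$$\ll V(CR^2X_1\Lambda^{-1/4})\ll V(X_1)\Lambda^{-d/5}.$$

Suppose now that $|q|<\Lambda^{1/2}$. Then $|\alpha-a/q|\gg\Lambda^{1/2}/X$, and \eqref{collision} gives $|u|\ll U:=X_1\Lambda^{-1/2}$. Note that $U\gg1$. Put $U'=RX_1$. Fix $\gamma'$, and choose $k\in\tilde K$ with $\gamma'^*\gamma'\leq k\cdot\diag(CU',1)$, where the entries denote scalar $n\times n$ blocks. Then every $\gamma$ satisfies $\gamma^*\gamma\leq Ck\cdot\diag(U',U)$. Let $g_0=k\diag(t^{-1},t)k^*\in G$ with $t^4=U'/U$. It follows that
$$f(\gamma g_0)\ll(UU')^{1/2}=R^{1/2}X_1\Lambda^{-1/4}.$$
By \eqref{discrete} there are $\ll V(X_1)\Lambda^{-d/5}$ such $\gamma$.
\end{proof}

\subsection{Verification of Hypothesis W}
Fix $x$ and $z$ in \eqref{bilinear}, and put $\lambda=\Lambda^{-n^2/(50C_1)}$. By \eqref{factor2} the inner sum is a sum over $\Pc_s$, so it is at most $Z^{d+1}$. By Theorem \ref{global}, the characters at which it is at least $\lambda Z^{d+1}$ are covered by
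$$\ll\lambda^{-C_1}Z^{n^2/100}\ll\Lambda^{n^2/25}$$
translates of $\Nc(1/Z)$. There are $\ll V(X_1)$ good elements $\gamma_1$. By Lemma \ref{spread} the double sum in \eqref{bilinear} is therefore
$$\ll V(X_1)Z^{d+1}\big(\lambda+\Lambda^{n^2/25-d/5}\big)\ll V(X_1)Z^{d+1}\lambda,$$
since $d/5\geq0.09\,n^2$. Further
$$V(X_1)Z^{d+1}\ll V(X)X_2R^{6sn^2}=V(X)X_2\Lambda^{n^2/(100C_1)}.$$
Altogether
$$\Phi(\alpha)\ll V(X)\Big(\Lambda^{-2000}+\Lambda^{\frac32(16008n+1)-n^2/(100C_1)}\Big).$$
As $C_1$ is absolute, the second exponent is below $-2000$ once $n$ exceeds an absolute constant. This proves Hypothesis W, and with it Theorems \ref{thm main} and \ref{thm sphere}.

\section{Appendix: Fourier decay on the cone}

\begin{proof}[Proof of Lemma \ref{cone}]
Put $\sI(\xi)=\int_{\tilde K}e^{-|(k^*\xi k)_{11}|^2}dk$. We have $\hat\sigma_0(\xi)\ll\sI(\xi')$ for $|\xi-\xi'|\leq1$. So it suffices to show that $\int_{|\xi|\leq T}\sI(\xi)^{p_0}d\xi\ll T^{\e n^2}$ for $T\geq1$.

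Let $B$ be a Gaussian random $n\times n$ matrix with $B\pm B^*=0$, the sign being that in $J$. Write $\xi=\left(\begin{smallmatrix}\xi_0&\xi_1\\\xi_1^*&\xi_2\end{smallmatrix}\right)$ and
$$Q=\xi_0+\xi_1B+B^*\xi_1^*+B^*\xi_2B,\qquad\sI_1(\xi)=\E\,e^{-|Q|^2}.$$
The matrix $k_B=\left(\begin{smallmatrix}\1&\pm B\\B&\1\end{smallmatrix}\right)(\1+B^*B)^{-1/2}$ lies in $\tilde K$. If $B$ has operator norm at most $1$, then $|Q|\leq2|(k_B^*\xi k_B)_{11}|$. By invariance of $dk$ we get $\sI(\xi)\ll\int\sI_1(k^*\xi k/2)\,dk$. By Jensen's inequality it is enough to treat $\sI_1$ in place of $\sI$.

Let $m\geq5$, and choose disjoint sets $I_1,\dots,I_m\subset\{1,\dots,n\}$ of size $u=\lfloor n/m\rfloor$. For a $u\times u$ matrix $\zeta$ with singular values $s_i$ put $\psi(\zeta)=\prod_i(1+s_i^2)^{-\beta u/2}$. The Lebesgue measure has density $\prod_{i<j}|s_i^2-s_j^2|^\beta\prod s_i^{\beta-1}$ in the singular values, so $\psi^3$ is integrable. We claim that for $a\neq b$
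\begin{equation}\label{blocks}
\sI_1(\xi)\ll\psi\big((\xi_2)_{I_aI_b}\big),\qquad\text{and}\qquad\sI_1(\xi)\ll\psi\big((\xi_1)_{I_aI_b}\big)\ \text{ if }\xi_2=0.
\end{equation}
Let $I$ be a third one of the sets, and let $I'$ be the union of two further ones.

For the second bound we condition on all entries of $B$ except the block $B_1=B_{I_bI}$ and its mirror image. Then $Q_{I_aI}$ is $(\xi_1)_{I_aI_b}B_1$ plus a constant, and the Gaussian integral over $B_1$ gives the bound.

For the first bound we leave $B_1=B_{I_aI}$ and $B_2=B_{I_bI'}$ free. Their mirror images lie outside the columns $I\cup I'$. So with $\zeta=(\xi_2)_{I_aI_b}$ the block $Q_{II'}$ is $B_1^*\zeta B_2$ plus an affine function of $(B_1,B_2)$. We write $e^{-|Q_{II'}|^2}$ as the mean of $e^{i\sqrt2\la H,Q_{II'}\ra}$ over a standard Gaussian $u\times2u$ matrix $H$, with singular values $h_l$. The real bilinear form $\la H,B_1^*\zeta B_2\ra$ has the singular values $s_ih_l$, each $\beta$ times. Integration over $B_1$ and $B_2$ therefore gives the bound
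$$\E_H\prod_{i,l}(1+2s_i^2h_l^2)^{-\beta/2}\leq\psi(\zeta)\ \E_H\prod_l\min(1,h_l)^{-\beta u}.$$
The last mean is finite, since the density of the $h_l$ contains the factor $\prod h_l^{\beta(u+1)-1}$. This proves \eqref{blocks}.

Take $p_0=1+6m^2$. We bound $3m^2$ of the factors $\sI_1$ by the first inequality in \eqref{blocks}, using each block with $a<b$ three times. Then
$$\int_{|\xi|\leq T}\sI_1^{p_0}\,d\xi\ll\int_{|\xi_2|\leq T}\prod_{a<b}\psi\big((\xi_2)_{I_aI_b}\big)^3\Big(\iint\sI_1(\xi)^{1+3m^2}e^{-|\xi_1|^2/T^2}d\xi_0\,d\xi_1\Big)d\xi_2.$$
The inner integral is a mean, over independent copies of $B$, of Gaussian integrals in $(\xi_0,\xi_1)$ in which $\xi_2$ enters only as a shift. So it is largest for $\xi_2=0$. There we bound $3m^2$ factors by the second inequality in \eqref{blocks}, and integrate the last factor over $\xi_0$, which gives a constant.

All blocks with $a\neq b$ now contribute $O(1)$. The remaining entries of $\xi_1$ and $\xi_2$ make up at most $8n^2/m+16mn$ real variables, each of which contributes $O(T)$. For $m\geq16/\e$ and large $n$ the total is $\ll T^{\e n^2}$.
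\end{proof}

\end{document}
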